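\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,a4wide}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\M{\mathcal{M}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\area}{area}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Approximate Diagonalization with Bounds Independent of the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every matrix of norm at most one is within distance $\varepsilon$ of a matrix whose eigenvector condition number is bounded in terms of $\varepsilon$ alone. Hence every quasidiagonal operator is a norm limit of algebraic quasidiagonal operators, which answers a question of Davidson, Herrero and Salinas. The approximation theorem also holds in finite von Neumann algebras.
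\end{abstract}

\maketitle

\section{Introduction}

Diagonalizable matrices are dense among complex matrices, but the usual proof gives no control of the diagonalizing similarity. The need for such control arose first in operator theory. Voiculescu \cite{Voi} identified the norm closure of the algebraic operators on Hilbert space, and this closure contains the quasidiagonal operators of Halmos \cite{Hal}. In 1989, Davidson, Herrero and Salinas \cite{DHS} asked whether a quasidiagonal operator can always be approximated by algebraic operators which are themselves quasidiagonal. This calls for an approximation theorem for matrices that is uniform in their size. One cannot simply cut a matrix into blocks of bounded size, as an example of Szarek \cite{Sza} shows. Marcoux \cite{Mar} described the limits of algebraic quasidiagonal operators and recorded the question as open. We know of no later solution.

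The same difficulty appears in numerical analysis. Davies \cite{Dav} conjectured that a perturbation of size $\varepsilon$ can bring the eigenvector condition number of an $n\times n$ contraction down to $c_n/\varepsilon$. Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} proved this, with the bound $4n^{3/2}(1+1/\varepsilon)$, by adding a Gaussian matrix. See \cite{JSS} for real perturbations, and \cite{BGKS} for perturbations which move the pseudospectrum off a grid. All these estimates deteriorate polynomially with $n$.

The aim of this paper is to remove the dimension. The idea comes from the work of Aadi, Cruz, Hartmann and Kellay \cite[Lemma 2.1]{ACHK} on multiple zeros in Bergman spaces, which follows the Fock space argument of \cite{BHKM}. They spread the mass of a zero over a disk of \emph{critical radius}, chosen so that the resulting density matches the Laplacian of the weight. This increases the function and preserves its growth bound, and Jensen's formula then limits the room available to the zeros. In particular, the growth bound cannot be attained inside a critical disk. We apply this to determinants, viewed as functions of the perturbation.\\

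Let us fix the notation. We write $M_n$ for the complex $n\times n$ matrices, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

\begin{definition}
For an element $B$ of a unital $C^*$-algebra, let
\[
\kappa(B)=\inf\big\{\|S\|\,\|S^{-1}\| : SBS^{-1}\text{ is normal}\big\},
\]
where $S$ runs over the invertible elements of the algebra and $\inf\emptyset=\infty$.
\end{definition}

For a matrix, $\kappa(B)$ is the eigenvector condition number. Here is our main result.

\begin{theorem}\label{ThmMain}
There is an absolute constant $C$ with the following property. For $0<\varepsilon\le1$ there is a set $\Lambda\subset\C$ of at most $C\varepsilon^{-4}$ points such that, for every $n$ and every $A\in M_n$ with $\|A\|\le1$, some $B\in M_n$ satisfies
\[
\|A-B\|\le\varepsilon,\qquad \sigma(B)\subset\Lambda,\qquad \kappa(B)\le \exp(C\varepsilon^{-4}).
\]
\end{theorem}

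\begin{definition}
An operator on a separable Hilbert space is block-diagonal if it is an orthogonal direct sum of operators on finite-dimensional spaces, and quasidiagonal if it is a norm limit of block-diagonal operators. It is algebraic if a nonzero polynomial annihilates it.
\end{definition}

The question of Davidson, Herrero and Salinas thus has a positive answer, in a strong form.

\begin{corollary}\label{CorQD}
Every quasidiagonal operator is a norm limit of block-diagonal operators which are similar to normal operators with finite spectrum. In particular, it is a norm limit of algebraic quasidiagonal operators.
\end{corollary}

For the individual eigenvalues we obtain a much better dependence on $\varepsilon$.

\begin{theorem}\label{ThmEig}
Let $A\in M_n$, $\|A\|\le1$ and $0<\varepsilon\le1$. There is a diagonalizable $B\in M_n$ with $\|A-B\|\le\varepsilon$ whose spectral idempotents $P_i$, one for each distinct eigenvalue, satisfy
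\[
\sum_i|\langle P_iu,v\rangle|^2\le 25\,\varepsilon^{-2}
\]
for all unit vectors $u,v$. In particular $\|P_i\|\le5/\varepsilon$ for every $i$, and $\kappa(B)\le 5n/\varepsilon$.
\end{theorem}

The bound on $\|P_i\|$ is optimal up to a power of $\log(1/\varepsilon)$, and the bound on $\kappa(B)$ improves that of \cite{BKMS} by a factor of order $\sqrt n$. We do not determine the best dimension-free bound for $\kappa(B)$. It lies between $\varepsilon^{-1}$, up to a logarithmic factor, and the bound of Theorem \ref{ThmMain}. In particular, we leave open whether Davies' constant $c_n$ can be taken independent of $n$.\\

The role of the critical radius is most visible in the next statement.

\begin{theorem}\label{ThmPlank}
Let $A_1,\dots,A_m\in M_n$ and let $t_1,\dots,t_m>0$ satisfy $\sum t_j^2\le1$. There is $E\in M_n$ with $\|E\|\le1$ such that every $A_j+E$ is invertible and
\[
\|(A_j+E)^{-1}\|\le 1/t_j,\qquad 1\le j\le m.
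\]
\end{theorem}

The condition $\sum t_j^2\le1$ is sharp already for $n=1$, since the closed unit disk can be covered by finitely many open disks of total area arbitrarily close to $\pi$. The theorem is a relative of Ball's complex plank theorem \cite{Bal}. Ortega-Moreno \cite{OM} proved Ball's theorem by maximizing a product of linear forms, and Glazyrin, Karasev and Polyanskii \cite{GKP} extended this to products of polynomials with a Gaussian weight. We use an extremal problem of the same kind. For determinants, which have degree $n$, the polynomial plank theorem gives only $\|E\|_2\le\sqrt n$. Our additional observation is that a determinant is affine on every line of rank-one direction. Working on these lines gives control of the operator norm.

Theorems \ref{ThmMain} and \ref{ThmPlank} have counterparts in finite von Neumann algebras. In particular, the elements similar to normal elements with finite spectrum are norm dense in every $\mathrm{II}_1$ factor. Some finiteness is needed, because the Fredholm index keeps the unilateral shift away from all operators with finite spectrum.\\

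Section 2 contains the estimates for subharmonic functions. The results stated above are proved in Section 3, and Section 4 deals with von Neumann algebras. We use the following conventions:
\begin{itemize}
\item $D(a,r)$ is the open disk of center $a$ and radius $r$;
\item $x\lesssim y$ means $x\le Cy$ for an absolute constant $C$.
\end{itemize}

\section{Critical disks and a Jensen type estimate}

Our weight is $|\zeta|^2$. The Laplacian of $p\log|\zeta-a|^2$ has mass $4\pi p$, which is also the mass of $\Delta|\zeta|^2$ on $D(a,\sqrt p)$. So the critical radius of a zero of multiplicity $p$ is $\sqrt p$.

Let $h$ be subharmonic on $\C$ and fix $\zeta_0$ with $h(\zeta_0)>-\infty$. For a circle $\Gamma$, define the excess
\[
\ex(\Gamma)=\max_{\zeta\in\Gamma}\big(h(\zeta)-|\zeta|^2\big)-\big(h(\zeta_0)-|\zeta_0|^2\big).
\]
We also put $\psi(x)=x-1-\log x$. This function decreases on $(0,1]$, vanishes at $1$ and increases on $[1,\infty)$. Part (a) below is a Euclidean form of the redistribution step in \cite{BHKM,ACHK}. The parameter $\rho$ is needed only in Section 4.

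\begin{lemma}\label{LemDisk}
\begin{enumerate}[label=(\alph*)]
\item Let $p>0$, $0\le\rho<\sqrt p$ and $d=|\zeta_0-a|<\sqrt p$. Suppose that
\[
h=h_0+pU,\qquad U(\zeta)=\int\log|\zeta-b|^2\,d\nu(b),
\]
where $h_0$ is subharmonic and $\nu$ is a probability measure on $\{|b-a|\le\rho\}$. Then
\[
\ex\big(\partial D(a,\sqrt p)\big)\ge 2p\log\frac{\sqrt p-\rho}{d+\rho}-p+d^2 .
\]
For $\rho=0$ the right hand side equals $p\,\psi(d^2/p)>0$.
\item If $h(\zeta)\le\log|\zeta|^2+O(1)$ at infinity and $|\zeta_0|>1$, then
\[
\ex\big(\partial D(0,1)\big)\ge\psi(|\zeta_0|^2)>0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Spreading the mass uniformly over the critical disk replaces $pU$ by $|\zeta-a|^2$ there, up to a constant. The resulting difference with the weight,
\[
w(\zeta)=h_0(\zeta)+|\zeta-a|^2-|\zeta|^2,
\]
is subharmonic. Hence $w(\zeta_1)\ge w(\zeta_0)$ for some $\zeta_1$ with $|\zeta_1-a|=\sqrt p$. Since $h-|\zeta|^2=w+pU-|\zeta-a|^2$, the excess is at least
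\[
\big(pU(\zeta_1)-p\big)-\big(pU(\zeta_0)-d^2\big).
\]
It remains to note that $U(\zeta_1)\ge2\log(\sqrt p-\rho)$ and $U(\zeta_0)\le2\log(d+\rho)$.

(b) The function $h-\log|\zeta|^2$ is subharmonic for $\zeta\ne0$ and bounded above near infinity. By the maximum principle, $h(\zeta_1)\ge h(\zeta_0)-\log|\zeta_0|^2$ for some $\zeta_1$ on the unit circle. This is the claim.
\end{proof}

We can now describe the zeros as seen from a maximum point.

\begin{theorem}\label{ThmJensen}
Let $\mu$ be a probability measure, let $g$ be a complex measurable function with $\log^+|g|\in L^1(\mu)$, and let $\zeta_0\in\C$. Set
\[
h(\zeta)=\int\log|1+(\zeta-\zeta_0)g|^2\,d\mu .
\]
If $h(\zeta)-|\zeta|^2$ attains its maximum over $\C$ at $\zeta_0$, then
\begin{enumerate}[label=(\alph*)]
\item $|\zeta_0|\le1$;
\item $\mu\{g=w\}\le|w|^{-2}$ for every $w\ne0$;
\item $\mu\{|g|\ge t\}\le e\,t^{-2}$ for every $t>0$.
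\end{enumerate}
\end{theorem}

\begin{proof}
We have $h(\zeta_0)=0$ and $|1+(\zeta-\zeta_0)g|\le(1+|\zeta-\zeta_0|)(1+|g|)$. So $h$ is subharmonic and $h\le\log|\zeta|^2+O(1)$ at infinity. No circle has positive excess, and (a) follows from Lemma \ref{LemDisk}(b).

Suppose $p=\mu\{g=w\}>0$ and put $a=\zeta_0-1/w$. Then $h$ is the sum of $p\log|\zeta-a|^2$ and a subharmonic function. Lemma \ref{LemDisk}(a) gives $|\zeta_0-a|\ge\sqrt p$, which is (b).

Finally, average the inequality $h(\zeta)\le|\zeta|^2-|\zeta_0|^2$ over the circle $|\zeta-\zeta_0|=r$. By Jensen's formula,
\[
\int\log^+\big(r^2|g|^2\big)\,d\mu\le r^2 .
\]
For $r=\sqrt e/t$ the integrand is at least $1$ on $\{|g|\ge t\}$, which proves (c).
\end{proof}

\section{Planks and diagonalization in $M_n$}

\subsection{Local estimates for the resolvent}

One extremal problem provides all the perturbations needed in this section.

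\begin{lemma}\label{LemMax}
Let $\mu$ be a compactly supported probability measure on $M_n$. There is $E\in M_n$ such that $X+E$ is invertible for $\mu$-almost every $X$, and
\begin{enumerate}[label=(\alph*)]
\item $\|E\|\le1$;
\item $\|(X+E)^{-1}\|\le\mu(\{X\})^{-1/2}$ for every atom $X$ of $\mu$;
\item $\mu\{X:|\langle(X+E)^{-1}u,v\rangle|\ge t\}\le e\,t^{-2}$ for all unit vectors $u,v$ and all $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider
\[
\Phi(E)=\int\log|\det(X+E)|^2\,d\mu(X)-\|E\|_2^2 .
\]
This function is upper semicontinuous by Fatou's lemma. It is finite at large multiples of the identity and tends to $-\infty$ at infinity. It therefore has a finite maximum at some $E$. In particular $\log|\det(X+E)|\in L^1(\mu)$, and $X+E$ is invertible almost everywhere.

Fix unit vectors $u,v$ and put
\[
g(X)=\langle(X+E)^{-1}u,v\rangle,\qquad \zeta_0=\langle Ev,u\rangle,\qquad E(\zeta)=E+(\zeta-\zeta_0)uv^* .
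\]
Cramer's rule shows that $\log^+|g|\in L^1(\mu)$. Since $uv^*$ has rank one,
\[
\det(X+E(\zeta))=\det(X+E)\,\big(1+(\zeta-\zeta_0)g(X)\big).
\]
Moreover $\|E(\zeta)\|_2^2=\|E\|_2^2-|\zeta_0|^2+|\zeta|^2$. With $h$ as in Theorem \ref{ThmJensen}, we obtain
\[
\Phi(E(\zeta))-\Phi(E)=h(\zeta)-|\zeta|^2+|\zeta_0|^2 .
\]
The left hand side is never positive, so that theorem applies. It gives $|\langle Ev,u\rangle|\le1$, then $|g(X)|^2\le1/\mu(\{X\})$ at the atoms, and also (c). The matrix $E$ does not depend on $u,v$. Taking suprema over $u,v$ yields (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPlank}]
Apply Lemma \ref{LemMax} to $\mu=\sum p_j\delta_{A_j}$, where $p_j=t_j^2/\sum_i t_i^2\ge t_j^2$.
\end{proof}

\begin{lemma}\label{LemRes}
Let $A\in M_n$ and $\varepsilon>0$, and put $K=5/\varepsilon$. There is $B\in M_n$ with $\|A-B\|\le\varepsilon$ such that
\begin{equation}\label{weak}
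\area\big\{\lambda\in D(0,3):|\langle(B-\lambda)^{-1}u,v\rangle|\ge t\big\}\le\frac{\pi K^2}{t^2}
\end{equation}
for all unit vectors $u,v$ and all $t>0$.
\end{lemma}

\begin{proof}
Let $\mu$ be the image of normalized area measure on $D(0,3)$ under $\lambda\mapsto(A-\lambda)/\varepsilon$. Take $E$ from Lemma \ref{LemMax} and put $B=A+\varepsilon E$. For $X=(A-\lambda)/\varepsilon$ we have $(X+E)^{-1}=\varepsilon(B-\lambda)^{-1}$. So the area in \eqref{weak} is at most $9\pi e/(\varepsilon t)^2$, and $9e<25$.
\end{proof}

\subsection{Conditioning of the eigenvalues}

We need a standard way of passing from idempotents to a similarity.

\begin{lemma}\label{LemSim}
In a unital $C^*$-algebra, let $B=\sum_{i=1}^r\lambda_iP_i$, where the $P_i$ are idempotents with $\sum P_i=1$ and $P_iP_j=0$ for $i\ne j$. Then $\kappa(B)\le\sum\|P_i\|$.
\end{lemma}

\begin{proof}
We may discard the $P_i$ which vanish, and assume that the algebra acts on a Hilbert space. Put $s=\sum\|P_i\|$ and $H=\sum\|P_i\|^{-1}P_i^*P_i$. Then $\|H\|\le s$. By the Cauchy--Schwarz inequality,
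\[
\|x\|^2\le\Big(\sum\|P_ix\|\Big)^2\le s\,\langle Hx,x\rangle .
\]
So $S=H^{1/2}$ satisfies $\|S\|\|S^{-1}\|\le s$. Since $HP_i=P_i^*H$, the idempotents $SP_iS^{-1}$ are self-adjoint, and $SBS^{-1}$ is normal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmEig}]
Take $B$ from Lemma \ref{LemRes}. Its eigenvalues $\lambda_i$ lie in $D(0,3)$, because $\|B\|\le2$. For unit vectors $u,v$, consider the rational function $g(\lambda)=\langle(B-\lambda)^{-1}u,v\rangle$. Near a pole of order $k$, the set $\{|g|\ge t\}$ has area of order $t^{-2/k}$ as $t\to\infty$. By \eqref{weak} all poles are simple. As $u,v$ are arbitrary, $B$ is diagonalizable and
\[
g(\lambda)=\sum_i\frac{\langle P_iu,v\rangle}{\lambda_i-\lambda}.
\]
Therefore $t^2\area\{|g|\ge t\}\to\pi\sum|\langle P_iu,v\rangle|^2$ as $t\to\infty$, and \eqref{weak} bounds the sum by $K^2$. The estimate for $\kappa(B)$ follows from Lemma \ref{LemSim}.
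\end{proof}

Let us justify the remarks on optimality made in the introduction. Let $\varepsilon\le1/2$, and let $A$ be the nilpotent Jordan block of size $n=\lceil\log_2(1/\varepsilon)\rceil$. Suppose that $B$ is diagonalizable and $\|A-B\|\le\varepsilon$. By comparing areas, we find $\lambda$ with $|\lambda|\le1/2$ at distance at least $1/(3\sqrt n)$ from $\sigma(B)$. The vector $x=(1,\lambda,\dots,\lambda^{n-1})$ satisfies $\|(B-\lambda)x\|\le2\varepsilon\|x\|$. Hence
\[
\frac1{2\varepsilon}\le\|(B-\lambda)^{-1}\|\le3\sqrt n\,\min\Big(\kappa(B),\ n\max_i\|P_i\|\Big).
\]

\subsection{Diagonalization in $M_n$}

For $0<\delta\le1$ let
\[
\Lambda_\delta=\{c\in\delta(\Z+i\Z):|\operatorname{Re}c|\le2,\ |\operatorname{Im}c|\le2\},\qquad N_\delta=\#\Lambda_\delta .
\]
We have $9\delta^{-2}\le N_\delta\le25\delta^{-2}$. The closed squares of side $\delta$ centered at the points of $\Lambda_\delta$ will be called cells. The interior of their union contains the disk $\{|\lambda|\le3/2\}$.

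\begin{lemma}\label{LemAlg}
Let $B$ be an element of a unital $C^*$-algebra with $\|B\|\le2$ and $\prod_{c\in\Lambda_\delta}(B-c)=0$. Then $\sigma(B)\subset\Lambda_\delta$ and $\kappa(B)\le50^{N_\delta}$.
\end{lemma}

\begin{proof}
Write $N=N_\delta$. By Lagrange interpolation, $B=\sum cP_c$, where the elements
\[
P_c=\prod_{c'\in\Lambda_\delta\setminus\{c\}}\frac{B-c'}{c-c'}
\]
are idempotents as in Lemma \ref{LemSim}. Each numerator has norm at most $5$. For $r\ge\delta$, at most $9r^2/\delta^2$ lattice points lie within distance $r$ of $c$. So the $j$-th nearest point $c'\neq c$ satisfies $|c-c'|\ge\delta\sqrt j/3$. Using $(N-1)!\ge((N-1)/e)^{N-1}$ and $\delta^2(N-1)\ge1$, we get
\[
\prod_{c'\ne c}|c-c'|\ge\Big(\frac{\delta\sqrt{N-1}}{3\sqrt e}\Big)^{N-1}\ge5^{-(N-1)} .
\]
Thus $\|P_c\|\le25^{N-1}$, and Lemma \ref{LemSim} gives $\kappa(B)\le N\,25^{N-1}\le50^N$.
\end{proof}

The last step replaces the diagonal blocks of a triangular form by scalars. This is a familiar device in approximation by algebraic operators, and \eqref{weak} makes its cost small. We prove Theorem \ref{ThmMain} in the following explicit form.

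\begin{theorem*}
Let $0<\varepsilon\le1$ and $\delta=\varepsilon^2/80$. For every $A\in M_n$ with $\|A\|\le1$ there is $B\in M_n$ with $\|A-B\|\le\varepsilon$, $\sigma(B)\subset\Lambda_\delta$ and $\kappa(B)\le50^{N_\delta}$.
\end{theorem*}

\begin{proof}
Apply Lemma \ref{LemRes} with $\varepsilon/2$. We obtain $T$ with $\|A-T\|\le\varepsilon/2$ which satisfies \eqref{weak} with $K=10/\varepsilon$. Note that $\|T\|\le3/2$.

Assign each eigenvalue of $T$ to one cell containing it, and order $\Lambda_\delta$ arbitrarily. Schur's theorem, with the eigenvalues listed cell by cell, gives an orthogonal decomposition $\C^n=\bigoplus_{c\in\Lambda_\delta}W_c$ in which $T$ is block upper triangular. The diagonal block $T_c$ acting on $W_c$ has its spectrum in $D(c,\delta)$. Some $W_c$ may be zero. We claim that for the others
\begin{equation}\label{block}
\|T_c-c\|\le4K\delta=\varepsilon/2 .
\end{equation}

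Let $u,v\in W_c$ be unit vectors and put $g(\lambda)=\langle(T_c-\lambda)^{-1}u,v\rangle$. The inverse of a block triangular matrix has the inverses of its diagonal blocks on the diagonal. So $g(\lambda)=\langle(T-\lambda)^{-1}u,v\rangle$ for $\lambda\notin\sigma(T)$. Since $D(c,2\delta)\subset D(0,3)$, the estimate \eqref{weak} gives
\[
\int_{D(c,2\delta)}|g|\,dx\,dy\le\int_0^\infty\min\Big(4\pi\delta^2,\frac{\pi K^2}{t^2}\Big)dt=4\pi K\delta .
\]
On the other hand, for $\delta\le r\le2\delta$, Cauchy's formula for $T_c$ gives
\[
|\langle(T_c-c)u,v\rangle|=\frac1{2\pi}\Big|\int_{|\lambda-c|=r}(\lambda-c)g(\lambda)\,d\lambda\Big|\le\frac\delta\pi\int_{|\lambda-c|=r}|g(\lambda)|\,|d\lambda| .
\]
Averaging over $r\in[\delta,2\delta]$, we obtain $|\langle(T_c-c)u,v\rangle|\le4K\delta$. This proves \eqref{block}.

Now set
\[
B=T-\bigoplus_c(T_c-c).
\]
The direct sum is orthogonal, so $\|B-T\|\le\varepsilon/2$ by \eqref{block}. Hence $\|A-B\|\le\varepsilon$ and $\|B\|\le2$. The matrix $B$ is block upper triangular and its diagonal blocks are the scalars $c$. Therefore $\prod_{c\in\Lambda_\delta}(B-c)=0$, and Lemma \ref{LemAlg} completes the proof.
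\end{proof}

\begin{proof}[Proof of Corollary \ref{CorQD}]
It is enough to approximate a block-diagonal operator $A=\bigoplus A_k$ with $\|A\|\le1$. Apply Theorem \ref{ThmMain} to every block, with the same $\varepsilon$. This gives matrices $B_k$ with $\|A_k-B_k\|\le\varepsilon$, and matrices $S_k$ such that $S_kB_kS_k^{-1}$ is normal with spectrum in the fixed finite set $\Lambda$. After multiplying $S_k$ by a scalar, both $\|S_k\|$ and $\|S_k^{-1}\|$ are bounded independently of $k$. Then $B=\bigoplus B_k$ is block-diagonal and $\|A-B\|\le\varepsilon$. The invertible operator $\bigoplus S_k$ conjugates $B$ to a normal operator with spectrum in $\Lambda$.
\end{proof}

\section{The case of finite von Neumann algebras}

Let $\M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. The argument of this section uses critical disks only, without Theorem \ref{ThmJensen}(c). It applies to matrices as well, and so gives a second proof of Corollary \ref{CorQD}.

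\subsection{Planks in $\M$}

We replace $\log|\det X|^2$ by
\[
L(X)=\tau(\log X^*X)=\inf_{s>0}\tau\big(\log(X^*X+s)\big)\in[-\infty,\infty),
\]
which is twice the logarithm of the Fuglede--Kadison determinant. Write $\|X\|_1=\tau(|X|)$. Closed balls for the operator norm are complete in the metric $\|\cdot\|_1$. We need three properties of $L$.

\begin{enumerate}[label=(\roman*)]
\item On each such ball, $L$ is upper semicontinuous for $\|\cdot\|_1$. Indeed, each function $\tau(\log(X^*X+s))$ is continuous there, by polynomial approximation.
\item The function $\zeta\mapsto L(X+\zeta Y)$ is subharmonic or identically $-\infty$ (see \cite{Bro}). Indeed, for $Z=X+\zeta Y$,
\[
\partial\overline\partial\,\tau\big(\log(Z^*Z+s)\big)=s\,\tau\big((Z^*Z+s)^{-1}Y^*(ZZ^*+s)^{-1}Y\big)\ge0 .
\]
\item If $V^*V=q$ is a projection, then $L(X+\zeta V)\le\tau(q)\log|\zeta|^2+O(1)$ at infinity. This follows from $|X+\zeta V|^2\le2\|X\|^2+2|\zeta|^2q$ and the operator monotonicity of the logarithm.
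\end{enumerate}

A maximizer need not exist, so we use Ekeland's principle \cite{Eke}. It states that if $\Phi\not\equiv-\infty$ is upper semicontinuous and bounded above on a complete metric space, and $\eta>0$, then there is a point $y$ with $\Phi(y)$ finite and $\Phi(y')\le\Phi(y)+\eta\operatorname{dist}(y,y')$ for all $y'$.

\begin{theorem}\label{ThmPlankM}
Let $A_1,\dots,A_m\in\M$ and let $t_1,\dots,t_m>0$ satisfy $\sum t_j^2<1$. There is $E\in\M$ with $\|E\|\le1$ such that every $A_j+E$ is invertible and $\|(A_j+E)^{-1}\|\le1/t_j$.
\end{theorem}

\begin{proof}
Put $p_j=t_j^2/\sum_i t_i^2$ and choose $\theta\in[1/2,1)$ with $\theta^4\ge\sum t_i^2$. It suffices to find $E$ with
\begin{equation}\label{goal}
\|E\|\le1/\theta,\qquad\|(A_j+E)^{-1}\|\le1/(\theta\sqrt{p_j}).
\end{equation}
Indeed, if $E$ satisfies \eqref{goal} for the elements $A_j/\theta$, then $\theta E$ is as required.

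Choose $\eta>0$ with $5\eta<\psi(\theta^{-2})$ and $2\eta<\psi(\theta^2)\min p_j$. On the ball $\{\|E\|\le4\}$, with the metric $\|\cdot\|_1$, consider
\[
\Phi(E)=\sum_jp_jL(A_j+E)-\tau(E^*E).
\]
This function is bounded above and upper semicontinuous. By (ii), it is finite at almost every scalar in the ball. Let $E$ be given by Ekeland's principle.

For a partial isometry $V\in\M$ with $q=V^*V\ne0$, put
\[
\zeta_0=\frac{\tau(V^*E)}{\tau(q)},\qquad E(\zeta)=E+(\zeta-\zeta_0)V,\qquad h(\zeta)=\frac1{\tau(q)}\sum_jp_jL\big(A_j+E(\zeta)\big).
\]
By (ii) and (iii), $h$ is subharmonic and $h\le\log|\zeta|^2+O(1)$ at infinity. We have
\[
\tau\big(E(\zeta)^*E(\zeta)\big)=\tau(E^*E)+\tau(q)\big(|\zeta|^2-|\zeta_0|^2\big),\qquad \|E(\zeta)-E\|_1=\tau(q)|\zeta-\zeta_0| .
\]
So the choice of $E$ gives
\begin{equation}\label{almost}
h(\zeta)-|\zeta|^2\le h(\zeta_0)-|\zeta_0|^2+\eta|\zeta-\zeta_0|\qquad\text{whenever }\|E(\zeta)\|\le4 .
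\end{equation}
We use this for two choices of $V$. Since $\M$ is finite, the partial isometry in a polar decomposition can be taken unitary.

\smallskip
\emph{The norm of $E$.} Suppose that $\|E\|>1/\theta$, and write $E=W|E|$ with $W$ unitary. Let $q\neq0$ be the spectral projection of $|E|$ for $[\|E\|-\rho,\|E\|]$, and let $V=Wq$. Then $\zeta_0$ belongs to this interval, so $\zeta_0>1/\theta$ if $\rho>0$ is small. For $|\zeta|=1$ we have $\|E(\zeta)\|\le\max(\|E\|,1+\rho)\le4$ and $|\zeta-\zeta_0|\le5$. Lemma \ref{LemDisk}(b) and \eqref{almost} give $\psi(\zeta_0^2)\le5\eta$, contrary to the choice of $\eta$. Thus $\|E\|\le1/\theta\le2$.

\smallskip
\emph{The inverses.} Fix $j$ and write $p=p_j$ and $X=A_j+E=W|X|$, with $W$ unitary. Let $d=\min\sigma(|X|)$. We must show that $d\ge\theta\sqrt p$, so suppose the contrary. For $0<\rho<\sqrt p$, let $q\neq0$ be the spectral projection of $|X|$ for $[d,d+\rho]$, and let $V=Wq$. Then
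\[
A_j+E(\zeta)=W\big(|X|+(\zeta-\zeta_0)q\big).
\]
By the spectral theorem,
\[
\frac{L(A_j+E(\zeta))}{\tau(q)}=\text{const}+\int\log|\zeta-b|^2\,d\nu(b),
\]
where $\nu$ is a probability measure on the segment $\zeta_0-[d,d+\rho]$. Hence Lemma \ref{LemDisk}(a) applies with $a=\zeta_0-d$. On the circle $|\zeta-a|=\sqrt p$ we have $|\zeta-\zeta_0|\le2$, and so $\|E(\zeta)\|\le4$. Together with \eqref{almost}, the lemma gives
\[
2p\log\frac{\sqrt p-\rho}{d+\rho}-p+d^2\le2\eta .
\]
Letting $\rho\to0$, we find that $d>0$ and $p\,\psi(d^2/p)\le2\eta$. Since $d^2/p<\theta^2$, this contradicts the choice of $\eta$. So \eqref{goal} holds.
\end{proof}

\subsection{Diagonalization in $\M$}

We now move the spectrum off a grid, as in \cite{BGKS}, but with constants that do not depend on the algebra. With $m$ points on the grid, Theorem \ref{ThmPlankM} frees a disk of radius about $\varepsilon/\sqrt m$ around each of them. The spacing of the points is of order $1/m$, so these disks cover the grid when $m$ is large.

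\begin{theorem}
There is an absolute constant $C$ such that, for $0<\varepsilon\le1$ and $A\in\M$ with $\|A\|\le1$, some $B\in\M$ satisfies
\[
\|A-B\|\le\varepsilon,\qquad\#\sigma(B)\le C\varepsilon^{-6},\qquad\kappa(B)\le\exp(C\varepsilon^{-6}).
\]
\end{theorem}

\begin{proof}
Let $\delta\in(0,1]$, to be chosen below, and let $\Gamma$ be the union of the boundaries of the cells of $\Lambda_\delta$. Divide each side of each cell into $k=\lceil6400/\varepsilon^2\rceil$ equal parts. This gives points $\lambda_1,\dots,\lambda_m$, with $m\le100k/\delta^2$, and every point of $\Gamma$ is within $\delta/k$ of one of them.

Apply Theorem \ref{ThmPlankM} with $A_j=2(A-\lambda_j)/\varepsilon$ and $t_j=1/(2\sqrt m)$. The element $T=A+\varepsilon E/2$ satisfies $\|A-T\|\le\varepsilon/2$ and
\[
\|(T-\lambda_j)^{-1}\|\le\frac{4\sqrt m}{\varepsilon}\le R,\qquad\text{where } R=\frac{40\sqrt k}{\varepsilon\delta}.
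\]
Since $R\delta/k\le1/2$, a Neumann series shows that $\Gamma$ misses $\sigma(T)$ and that
\[
\|(T-\lambda)^{-1}\|\le2R\lesssim\varepsilon^{-2}\delta^{-1},\qquad\lambda\in\Gamma .
\]

Write $\Lambda_\delta=\{c_1,\dots,c_N\}$, and let $P_i\in\M$ be the Riesz idempotent of $T$ for the cell centered at $c_i$. As $\|T\|\le3/2$, we have $\sum P_i=1$. Integration over the boundary of the cell gives $\|(T-c_i)P_i\|\lesssim\delta\varepsilon^{-2}$. We take $\delta$ to be a sufficiently small absolute multiple of $\varepsilon^3$, so that
\[
\|(T-c_i)P_i\|\le\varepsilon/2,\qquad1\le i\le N .
\]

Let $Q_i\in\M$ be the orthogonal projection onto the range of $P_1+\dots+P_i$. Put $Q_0=0$ and $q_i=Q_i-Q_{i-1}$. The range of each $Q_i$ is invariant under $T$. If $x$ is in the range of $q_i$, then $x-P_ix$ is in the range of $Q_{i-1}$. It follows that
\[
q_i(T-c_i)q_i=q_i(T-c_i)P_i\,q_i .
\]
The projections $q_i$ are mutually orthogonal, so
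\[
B=T-\sum_iq_i(T-c_i)q_i
\]
satisfies $\|B-T\|\le\varepsilon/2$. Thus $\|A-B\|\le\varepsilon$ and $\|B\|\le2$. Finally, $B-c_i$ maps the range of $Q_i$ into that of $Q_{i-1}$, whence $\prod_i(B-c_i)=0$. Since $N\lesssim\varepsilon^{-6}$, Lemma \ref{LemAlg} gives the result.
\end{proof}

\end{document}
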